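\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\LL}{\mathsf L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\title{A sharp Weinstock inequality on convex polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that, for every $N\geq5$, the regular $N$-gon uniquely maximizes
the first positive Steklov eigenvalue among convex $N$-gons of given
perimeter. The proof transplants the two first eigenfunctions of the
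regular polygon through a Blaschke product built from the exterior
angles. This keeps their energy unchanged and alters their mass by an
explicit quadratic form. Two complementary trial directions locate the
conformal base point, and a shift decomposition reduces the positivity
of the form to scalar inequalities.
\end{abstract}
\maketitle

\section{Introduction}

The Steklov spectrum gives the frequencies of a membrane whose mass is
carried by its boundary. It is also the spectrum of the
Dirichlet-to-Neumann map; see the survey \cite{GP}. For a convex polygon
$P$, its first positive eigenvalue is
\[
 \sigma_1(P)=\min\left\{\frac{\int_P|\nabla u|^2}{\int_{\partial P}u^2}:
 u\in H^1(P),\ \int_{\partial P}u=0,\ u|_{\partial P}\ne0\right\}.
\]
We write $A(P)$ for the area, $L(P)$ for the perimeter, and $P_N$ for a
regular $N$-gon. The products $\sigma_1L$ and $\sigma_1\sqrt A$ are
invariant under similarities.

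Weinstock proved that the disk maximizes $\sigma_1L$ among simply
connected planar domains \cite{Weinstock}. Following P\'olya and
Szeg\H{o} \cite{PS}, one expects the regular polygon to replace the disk
when the number of sides is prescribed. At fixed area, recent preprints
establish this for the first Dirichlet eigenvalue \cite{Li,Wang} and for
the first positive Neumann eigenvalue \cite{LXN}; the Neumann problem
had been solved earlier for triangles \cite{LS} and convex
quadrilaterals \cite{EO}. For the Steklov problem, Cheng, Gui, Hu, Li and
Yao proved that $\sigma_1L$ is strictly monotone along the regular
polygons \cite{CGHLY}. Triangles and convex quadrilaterals are the
subject of the preprints \cite{Davies,Pan}. Luo and Xie showed that $P_N$
maximizes $\sigma_1\sqrt A$ among simple $N$-gons \cite{LXS}.

The normalization in Weinstock's theorem is the perimeter. Since $P_N$
has the least perimeter among $N$-gons of given area, the perimeter
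inequality is the stronger of the two. To our knowledge it was open for
every $N\geq5$. We prove it for convex polygons in all these cases.

\begin{theorem}\label{thm:main}
Let $N\geq5$. Every convex $N$-gon $P$ satisfies
\[
 \sigma_1(P)L(P)\leq\sigma_1(P_N)L(P_N),
\]
with equality if and only if $P$ is regular.
\end{theorem}

\begin{corollary}\label{cor:main}
For $N\geq5$, the regular $N$-gon maximizes both $\sigma_1L$ and
$\sigma_1\sqrt A$ among convex polygons with at most $N$ sides.
\end{corollary}

Two difficulties have to be overcome. First, the value of $\sigma_1L$ at
$P_N$ differs from that at the disk only by a term of order $N^{-3}$,
and the eigenfunctions of $P_N$ have no closed form. A useful trial
space must contain these eigenfunctions when $P=P_N$, and must follow
the shape accurately to second order. Second, the trial functions need
zero mean. This fixes the base point of the conformal map only
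implicitly, while our mass estimate needs that point to be fairly central.

Our approach resembles the method by which Dai and Sun proved sharp bounds for
Neumann eigenvalue means on triangles \cite{DS}. They keep the exact
double eigenspace of the symmetric shape and give it a shape-dependent
correction that vanishes at equality. The correction comes from a Schur
complement, and its second-order gain is reduced by symmetry to scalar
comparisons. Like them, we keep the exact eigenspace. Here the pair of $P_N$ is
corrected by a Blaschke product, and the whole gain then appears in the
mass. Schur complements against two further directions exclude the
polygons whose base point is far from central. The idea of moving a
symmetric function to an asymmetric configuration at no cost in energy
is reminiscent of Dubinin's dissymmetrization \cite{Dubinin}. The
centering argument is due to Szeg\H{o} and Hersch \cite{Szego,Hersch}.
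A conformal and Perron--Frobenius treatment of regular polygons appears
in \cite{CGHLY}. None of the preprints above is used in the proof.

Our constants do not reach $N=3$ or $N=4$, and convexity is essential to
the construction. We make no claim about nonconvex polygons.

Section~\ref{sec:model} sets up the conformal model and describes the
regular polygon. Section~\ref{sec:trial} constructs the trial pair, and
Section~\ref{sec:center} locates its base point. The mass identity is
derived in Section~\ref{sec:mass} and estimated in
Section~\ref{sec:scalar}. Section~\ref{sec:completion} concludes the
proof. Appendix~\ref{app} verifies the numerical bounds.

\section{The conformal model and the regular polygon}\label{sec:model}

Throughout, $N\geq5$ and $s=1/N$. An integral without a domain is the
mean over the unit circle, and $\|\cdot\|$ is the corresponding $L^2$
norm. Let $D$ be the operator $z^n\mapsto nz^n$, and put
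$E(\psi)=\sum_n|n||\widehat\psi_n|^2$. For any Hermitian form we use the
same letter for its polarization.

After a similarity, a conformal map of the unit disk onto $P$ has
derivative $b^2$, where
\[
 b(z)=\prod_{k=1}^N(1-\bar z_kz)^{-\mu_k},\qquad
 |z_k|=1,\qquad 0<\mu_k<\frac12,\qquad \sum_k\mu_k=1.
\]
This is the Schwarz--Christoffel formula; the exterior angles are
$2\pi\mu_k$. The weight $\rho=|b|^2$ belongs to $L^p$ of the circle for
some $p>1$. Let $\LL=\int\rho$, and let $\nu$ be the probability measure
with density $\rho/\LL$. Conformal invariance of the Dirichlet integral gives
\begin{equation}\label{eq:Sigma}
 \Sigma(P):=\frac{\sigma_1(P)L(P)}{2\pi}
 =\inf_\psi\frac{E(\psi)}{\Var_\nu\psi},
\end{equation}
where $\psi$ runs over nonconstant complex functions of finite energy.

Define $\omega$ by
\begin{equation}\label{eq:omega}
 \frac{1+\omega}{1-\omega}=\sum_k\mu_k\frac{z_k+z}{z_k-z},
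 \qquad\text{so that}\qquad Db=\frac{\omega}{1-\omega}\,b.
\end{equation}
Then $\omega$ is a Blaschke product of degree $N$, with $\omega(0)=0$ and
$\omega(z_k)=1$. The function $J=D\omega/\omega$ is positive on the
circle. For every integrable $X$,
\begin{equation}\label{eq:push}
 \int X(\omega)=\int X,\qquad \int X(\omega)J=N\int X.
\end{equation}
The first formula is L\"owner's lemma and the second is a change of variables.

For $P_N$ with its central map we have $\omega=z^N$ and $b=\beta(z^N)$, where
$\beta(\zeta)=(1-\zeta)^{-s}=\sum_{k\geq0}\beta_k\zeta^k$. Recall the Fourier series
\begin{equation}\label{eq:fourier}
 |1-\zeta|^{2\gamma}=\frac{\Gamma(1+2\gamma)}{\Gamma(1+\gamma)^2}
 \sum_{k\in\mathbb Z}\frac{(-\gamma)_{|k|}}{(1+\gamma)_{|k|}}\zeta^k
 \qquad(\gamma>-1/2).
\end{equation}
Thus the Fourier coefficients of $|\beta|^2$ are proportional to
$r_k=(s)_{|k|}/(1-s)_{|k|}$. These numbers decrease in $|k|$ and increase
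in $s$. Convexity of $\operatorname{artanh}$ gives
$\frac{k+s}{k+1-s}\geq(\frac k{k+1})^{1-2s}$, so $k^{1-2s}r_k$ increases to
$\Gamma(1-s)/\Gamma(s)$. Hence, for $k\geq1$,
\begin{equation}\label{eq:r}
 \tfrac14k^{-3/5}\leq r_k\leq0.254\,k^{-3/5}\quad(N=5),\qquad
 r_k\leq0.203\,k^{-2/3}\quad(N\geq6).
\end{equation}
From now on, $\sigma=\Sigma(P_N)$.

\begin{lemma}[The regular profile]\label{lem:profile}
We have $\sigma<1$. There is a sequence with
$1=W_0\geq W_{-1}\geq W_1\geq W_{-2}\geq\cdots>0$ and
$\sum|1+Nk|W_k^2<\infty$ such that
\begin{equation}\label{eq:eigen}
 |1+Nk|\,W_k=\sigma\,(r*W)_k\qquad(k\in\mathbb Z).
\end{equation}
The numbers $F_k=\sum_jW_jW_{j+k}$ are nonincreasing for $k\geq0$.
\end{lemma}
\begin{proof}
For $P_N$, both forms in \eqref{eq:Sigma} split over the residue classes
of the frequency modulo $N$. On a class with nonzero frequencies
$n_k=j+Nk$, the reciprocal of the least quotient is at most the norm of
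the matrix $\bigl(|n_kn_i|^{-1/2}r_{k-i}\bigr)$, with equality if
$j\not\equiv0$. By Cauchy--Schwarz and \eqref{eq:r}, its squared
Hilbert--Schmidt norm is at most
\begin{equation}\label{eq:HS}
 \sum_kn_k^{-2}\sum_ir_i^2\leq1.73\sum_kn_k^{-2}.
\end{equation}
If $j\not\equiv\pm1$, then
$\sum n_k^{-2}\leq\pi^2/(25\sin^2(2\pi/5))<0.44$, so the quotient exceeds
one. The classes $\pm1$ are complex conjugate. For $j=1$ the matrix is
compact, positive semidefinite and has positive entries, one of them a
diagonal entry equal to one. Its norm is therefore a simple eigenvalue
larger than one, with a positive eigenvector. This proves $\sigma<1$ and
\eqref{eq:eigen}.

The eigenvector is the limit of normalized iterates of
$X\mapsto(r*X)_k/|1+Nk|$, started at the unit mass at zero. A sequence
tending to zero with the stated ordering is a nonnegative combination of
indicators of the nested intervals $[-k,k]$ and $[-k-1,k]$. Convolving
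such an indicator with $r$ gives a sequence that is symmetric about $0$
or $-1/2$ and decreases away from that point. So convolution preserves
the ordering, as does division by $|1+Nk|$. Finally, for nested
intervals $I$ and $I'$, the size of $I\cap(I'+k)$ is nonincreasing for
$k\geq0$. This gives the last assertion.
\end{proof}

The following bounds, proved in Appendix~\ref{app}, are all the
quantitative information about $W$ that we need.

\begin{lemma}\label{lem:bounds}
The sequence $W$ is summable, and
\[
 \sigma\geq0.946,\qquad W_{-1}\leq0.095\,\sigma,\qquad
 N\sum_k|k|W_k^2\leq(0.31\,\sigma)^2.
\]
The numbers $f_k=F_k/(2\sigma sr_1)$ satisfy, for $k\geq2$,
\begin{align*}
 f_1&\geq1.41,&1.17\,k^{-8/5}&\leq f_k\leq2.2\,k^{-8/5}&&(N=5),\\
 f_1&\geq1,&k^{-2}&\leq f_k\leq2\,k^{-5/3}&&(N\geq6).
\end{align*}
\end{lemma}

\section{The transplanted trial pair}\label{sec:trial}

Write $W(\zeta)=\sum_kW_k\zeta^k$, a continuous function on the circle.
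The real and imaginary parts of $zW(z^N)$ are first eigenfunctions of
$P_N$. For a general polygon we use
\[
 U(z)=z\,W(\omega(z)).
\]
Put
\[
 c=\sum_{k\geq1}F_kr_k,\qquad
 G(e^{i\phi})=\sum_{k\geq1}F_k\cos k\phi-c,\qquad
 \mathcal G=\int G(\omega)\rho.
\]

\begin{proposition}\label{prop:trial}
The conformal map can be chosen so that $\int U\rho=0$ and
$t:=\omega'(0)\in[0,1)$. For this choice,
\begin{equation}\label{eq:ritz}
 \Sigma(P)\leq\sigma\,\frac{F_0+2c}{F_0+2c+2\mathcal G/\LL}.
\end{equation}
\end{proposition}
\begin{proof}
For a trigonometric polynomial $X$, \eqref{eq:push} gives
\[
 \int D\bigl(zX(\omega)\bigr)\,\overline{zX(\omega)}
 =\int\bigl(X+J\,DX\bigr)(\omega)\,\overline{X(\omega)}
 =\sum_k(1+Nk)|X_k|^2.
\]
Since $\omega(0)=0$, the function $z\omega^k$ has only positive
frequencies if $k\geq0$ and only nonpositive ones if $k<0$. Treating the
two parts separately and passing to the limit, we obtain
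\[
 E(U)=\sum_k|1+Nk|W_k^2=\sigma(F_0+2c),
\]
by \eqref{eq:eigen}. Also $|W|^2=F_0+2c+2G$. Hence \eqref{eq:ritz} follows
once $U$ has mean zero.

Let $M_a(z)=(z-a)/(1-\bar az)$ for $|a|<1$. Moving the base point to $a$
replaces $z_k$ by $M_a(z_k)$. Let $\omega_a$ be the new Blaschke product
composed with $M_a$. We seek a zero of the continuous function
$\mathcal V(a)=\int M_aW(\omega_a)\rho$. By \eqref{eq:omega},
\[
 (1-|a|^2)\frac{1+\omega_a}{1-\omega_a}
 =\sum_k\mu_k\frac{(z_k-a)(1-\bar az)+(z-a)(1-\bar az_k)}{z_k-z}.
\]
As $a\to a_0$ with $|a_0|=1$, the right side tends to
$-2\bar a_0(z-a_0)\sum_k\mu_k(z_k-a_0)/(z_k-z)$, a nonzero rational
function. Thus $\omega_a\to1$ and $M_a\to-a_0$ almost everywhere on the
circle, and $\mathcal V(a)\to-a_0W(1)\LL$. Since $W(1)>0$, Brouwer's
theorem provides a zero. A rotation then makes $\omega'(0)$ nonnegative.
\end{proof}

We keep this choice of map. It remains to show that $\mathcal G>0$ for a
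nonregular polygon that could compete with $P_N$.

\section{Location of the base point}\label{sec:center}

The number $t$ vanishes at the center of a regular polygon and tends to
one as the base point approaches a side. It cannot be large for a competitor.

\begin{proposition}\label{prop:center}
If $\Sigma(P)\geq\sigma$, then $t\leq3/11$.
\end{proposition}
\begin{proof}
The form $Q=E-\sigma\Var_\nu$ is positive semidefinite. Its Schur
complement on the span of $z$ and any $\psi$ is nonnegative, so
\begin{equation}\label{eq:schur}
 |Q(\psi,z)|^2\leq Q(z)E(\psi).
\end{equation}
Put $m=\int\bar z\dd\nu$ and $m_1=\re m$. Then $Q(z)\leq0.054+|m|^2$.

\emph{The first direction.} By \eqref{eq:omega} and Stokes' formula,
\[
 \re\int(\omega+\dots+\omega^j)\rho
 =\lim_{r\to1}\frac1\pi\iint_{|z|<r}\re(1-\omega^j)\,|b'|^2\geq0.
\]
The sequence $W_k+W_{-k}$ decreases. Summation by parts therefore shows
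that $h=\int\overline{W(\omega)}\dd\nu$ has $\re h\geq1$.
Take $\psi=\overline{W(\omega)}$. Then $E(\psi)=N\sum|k|W_k^2$ by
\eqref{eq:push}, and $\int U\rho=0$ gives $Q(\psi,z)=W_{-1}t+\sigma hm$.
From \eqref{eq:schur} and Lemma~\ref{lem:bounds},
\begin{equation}\label{eq:m}
 m_1\leq R,\qquad |m|\leq R+0.095\,t,\qquad
 R:=0.31\sqrt{0.054+|m|^2}.
\end{equation}

\emph{The second direction.} Let $y=1/b=1-tz+\cdots$. This function is
bounded, $Dy$ lies in $H^p$ for some $p>1$, and $\re(Dy/y)=1/2$ on the
circle. Hence
\[
 2E(y)=\|y\|^2\leq1+\tfrac12\bigl(E(y)+t^2\bigr),\qquad
 E(y)\leq\frac{2+t^2}3.
\]
Take $\psi=z\re(1-y)$. Then $E(\psi)=E(y)/2$ and $E(\psi,z)=0$. Since
$y\rho=\bar b$, we have
\[
 \int\psi\bar z\dd\nu=1-\frac1\LL,\qquad
 \int\psi\dd\nu=\bar m-\frac t{2\LL}.
\]
Now \eqref{eq:schur} yields
\begin{equation}\label{eq:X}
 (1-X)\LL\leq1-\frac{tm_1}2,\qquad
 X:=|m|^2+\frac1{0.946}\sqrt{\frac{(0.054+|m|^2)(2+t^2)}6}.
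\end{equation}

\emph{Conclusion.} The Taylor coefficients of $b$ satisfy $b_0=1$,
$b_1=t$ and $\sum|b_n|^2=\LL$. Thus
\[
 \LL m_1=t+\re\sum_{n\geq1}b_{n+1}\bar b_n\geq t-\Bigl(\LL-1-\frac{t^2}2\Bigr).
\]
Combining this with \eqref{eq:X} gives, when $X<1$,
\begin{equation}\label{eq:t}
 (1-X)\Bigl(1+t+\frac{t^2}2\Bigr)\leq(1+m_1)\Bigl(1-\frac{tm_1}2\Bigr)\leq1+R.
\end{equation}
A bound for $t$ gives bounds for $|m|$, $R$ and $X$ through \eqref{eq:m}
and \eqref{eq:X}, and then a new bound for $t$ through \eqref{eq:t}.
Three passes suffice:
\[
\begin{array}{c|ccc|c}
 t&|m|&R&X&\text{new bound}\\\hline
 1&0.19&0.094&0.261&0.41\\
 0.41&0.121&0.082&0.182&0.29\\
 0.29&0.108&0.080&0.172&0.27
\end{array}
\]
The last entry is smaller than $3/11$.
\end{proof}

\section{The mass identity}\label{sec:mass}

We measure the distance from the regular polygon by
\[
 v=b-\beta(\omega),\qquad \varepsilon=1-sJ.
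\]
Then $v\in H^2$, $v(0)=0$, and $\varepsilon$ is real and bounded on the
circle. There \eqref{eq:omega} and \eqref{eq:push} give
\begin{equation}\label{eq:ode}
 \frac{1-\omega}{\omega}Dv-v=\beta(\omega)\varepsilon,\qquad
 \int X(\omega)\varepsilon=0\quad(X\in L^1).
\end{equation}
The first equation will turn the part of $\mathcal G$ that is linear in
$v$ into a quadratic form. Define, for $j\geq0$,
\[
 Y_j=\re\int(1-\omega^j)\,\bar v\,Dv,\qquad
 Z_j=\re\int\omega^j|v|^2,\qquad
 \Delta_j=Y_j-\sum_{i=1}^jZ_i.
\]
By \eqref{eq:ode}, the differences
\begin{equation}\label{eq:Xj}
 \Delta_j-\Delta_{j-1}=\re\int\omega^j\beta(\omega)\,\varepsilon\,\bar v
\end{equation}
are bounded in $j$.

We need two auxiliary sequences. First, there are $\lambda_k\geq0$ with
\begin{equation}\label{eq:lambda}
 F_j=(j-s)\lambda_j-2s\sum_{k>j}\lambda_k\quad(j\geq1),\qquad
 \sum_{j\geq1}F_j=\sum_{k\geq1}\bigl((1-2s)k+s\bigr)\lambda_k.
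\end{equation}
For a truncation of $F$ one solves backwards, and the solutions increase
to a limit by the second formula. Second, put
\[
 g_{k,j}=\frac{k(k+1)\beta_{k+1}}{(k+j)(k+j+1)}\,\frac{(1-s)_j}{j!}
 \qquad(k\geq1,\ j\geq0).
\]
Thus $\sum_jg_{k,j}\zeta^j=\beta_{k+1}\,{}_2F_1(1-s,k;k+2;\zeta)$.
Gauss's summation formula \cite[Chapter~2]{AAR} gives
\begin{equation}\label{eq:gauss}
 \sum_{j\geq0}g_{k,j}=s,\qquad\sum_{j\geq0}j\,g_{k,j}=(1-s)k.
\end{equation}

\begin{proposition}\label{prop:mass}
With $\gamma_j=s\lambda_{j+1}+\sum_k\lambda_kg_{k,j}\geq0$, we have
\begin{equation}\label{eq:mass}
 \mathcal G=\sum_{j\geq1}(F_j-F_{j+1})Y_j-c\|v\|^2+\sum_{j\geq1}\gamma_j\Delta_j.
\end{equation}
Moreover,
\begin{equation}\label{eq:moment1}
 \sum_{j\geq1}j\gamma_j=\frac{\sum_{k\geq1}F_k-c}{1-2s}-c.
\end{equation}
\end{proposition}
\begin{proof}
Let
$G_k(e^{i\phi})=(k-s)\cos k\phi-s-2s\sum_{1\leq j<k}\cos j\phi$.
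Induction gives $(k-s)r_k=s\sum_{|j|<k}r_j$, which says that
$\int G_k|\beta|^2=0$. It follows that $c=s\sum\lambda_k$ and
$G=\sum\lambda_kG_k$. Also $\sum j\gamma_j=\sum(k-s)\lambda_k$ by
\eqref{eq:gauss}, which proves \eqref{eq:moment1}.

Fix $k$, and put $\chi_i=\re\int\bar\omega^ib$. This vanishes for $i<0$.
Expanding $|b|^2$ gives
\begin{equation}\label{eq:expand}
 \int G_k(\omega)\rho=2\sum_{i\geq0}(G_k\beta)_i\,\chi_i+\int G_k(\omega)|v|^2,
\end{equation}
where the subscript $i$ denotes a Fourier coefficient. For $j\geq1$,
move the contour to a slightly smaller circle, integrate by parts and
use \eqref{eq:omega}. The result is
$\int\bar\omega^jJb=j^{-1}\sum_{i<j}\int\bar\omega^ib$. Therefore
\[
 e_j:=\re\int\omega^j\varepsilon\,\bar v
 =\re\int\omega^j\varepsilon\,\bar b=\chi_j-\frac sj\sum_{0\leq i<j}\chi_i.
\]
Set $\beta_j=0$ for $j<0$ and $K_j=j(\beta_{j-k}-\beta_{j+k})$. The
relation $j\beta_j=s\sum_{i<j}\beta_i$ gives, for $i\geq0$,
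\[
 K_i-s\sum_{j>i}\frac{K_j}j
 =(k-s)(\beta_{i-k}+\beta_{i+k})-2s\sum_{|j-i|<k}\beta_j=2(G_k\beta)_i.
\]
Both $K$ and $\chi$ are square summable, so Hardy's inequality allows us
to interchange the sums. The first term on the right of
\eqref{eq:expand} is thus
\[
 \sum_{j\geq1}K_je_j=\re\int K(\omega)\,\varepsilon\,\bar v,\qquad
 K(\zeta)=\sum_{j\geq1}K_j\zeta^j=D(\zeta^k\beta-T),
\]
where $T=\sum_{j\geq0}\beta_{j+k}\zeta^j=\beta_k\,{}_2F_1(k+s,1;k+1;\zeta)$.

Euler's transformation \cite[Chapter~2]{AAR} gives
$(1-\zeta)^{1+s}T'=\sum_jg_{k,j}\zeta^j$. With \eqref{eq:gauss}, we find that
\[
 \frac K\beta=(k-s)\zeta^k-s\sum_{1\leq j<k}\zeta^j
 +\sum_{j\geq1}g_{k,j}(\zeta+\dots+\zeta^j).
\]
Insert this in \eqref{eq:expand} and use \eqref{eq:Xj}. After collecting
the terms $Z_j$, we obtain
\[
 \int G_k(\omega)\rho=(k-s)(Y_k-Y_{k-1})-2sY_{k-1}-s\|v\|^2
 +s\Delta_{k-1}+\sum_{j\geq1}g_{k,j}\Delta_j.
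\]
Multiply by $\lambda_k$, sum over $k$, and sum by parts. All series
converge absolutely, because $Y_j$ and $\Delta_j$ are $O(j)$ and
$\sum k\lambda_k<\infty$.
\end{proof}

\section{Reduction to a scalar comparison}\label{sec:scalar}

We now bound every term of \eqref{eq:mass} by a form that is diagonal in
one fixed decomposition of $v$. Put
\[
 d=\frac{11}7,\qquad d_l=1+dl,\qquad
 \mathsf w(x)=1-\frac1{2\sqrt{1+x}}-\frac12\sqrt{(1-x)_+},\qquad
 w_j(l)=d_l\,\mathsf w\Bigl(\frac{dj}{d_l}\Bigr),
\]
and let $\theta_0=0.207$ and $\theta_l=0.4\,(l+1/2)^{1/4}$ for $l\geq1$.

\begin{lemma}\label{lem:shift}
If $t\leq3/11$, there are numbers $a_l\geq0$ with
$\sum_{l\geq0}a_l^2=\|v\|^2$ such that, for all $j\geq1$,
\[
 Y_j\geq\sum_lw_j(l)\,a_l^2,\qquad
 \Delta_j\geq-\sum_l\min\bigl\{0.4\,j,\ \theta_l\,j^{3/4}\bigr\}\,a_l^2.
\]
\end{lemma}
\begin{proof}
Multiplication by $\omega$ is an isometry $S$ of $H_0=zH^2$. The Wold
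decomposition \cite[Chapter~I]{NF} writes $v=\sum_l\omega^lv_l$ with
$v_l\in H_0\ominus\omega H_0$. Let $a_l=\|v_l\|$.
We prove the inequalities with $v$ replaced by an arbitrary polynomial
in $H_0$, for which only finitely many $a_l$ are nonzero. They then pass
to the dilates $v(rz)$ and to $v$. Indeed, the weights are bounded in
$l$, and $(1-\omega)D[v(rz)]\to(1-\omega)Dv$ in $L^2$ by dominated
convergence, since $s$ and all $\mu_k$ are less than $1/2$.

\emph{Energy lost under the backward shift.} We claim that, for every
polynomial $u\in H_0$,
\begin{equation}\label{eq:loss}
 E(u)-E(S^*u)\geq\|u\|^2+(d-1)\|S^*u\|^2.
\end{equation}
Factor $\omega$, and apply the adjoints of its factors one at a time,
starting with $z$. This first factor lowers the energy by exactly
$\|u\|^2$. Consider another factor, which after a rotation is
$B=(z-a)/(1-az)$ with $0\leq a<1$. Suppose its adjoint sends $z\psi$ to
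$z\eta$. Then
\[
 \psi=\psi(a)(1+aB)+B\eta,\qquad
 \|\psi\|^2-\|\eta\|^2=(1-a^2)|\psi(a)|^2.
\]
Let $\Pi=|B'|$, the Poisson kernel at $a$. The identity
$E(BX)=E(X)+\int\Pi|X|^2$ for holomorphic $X$, a case of Carleson's
formula \cite{Carleson}, gives
\[
 E(z\psi)-E(z\eta)=\int\Pi|\psi|^2-a^2|\psi(a)|^2.
\]
With $\kappa(a)=(1-a)/(1+a)$, we have
$\Pi-\kappa(a)=a(1+a)^{-2}|1+z|^2\,\Pi$. By subharmonicity,
$\int(\Pi-\kappa(a))|\psi|^2\geq a|\psi(a)|^2$. So this factor lowers the
energy by at least $\kappa(a)\|\psi\|^2\geq\kappa(a)\|S^*u\|^2$.
The moduli of the zeros of $\omega/z$ have product $t$, and
$\kappa(aa')\leq\kappa(a)+\kappa(a')$. Since $\kappa(t)\geq4/7=d-1$,
this proves \eqref{eq:loss}.

Iterating \eqref{eq:loss} gives $E(u)\geq\sum_ld_l\|u_l\|^2$ and
\[
 E(v)-E(S^{*j}v)\geq\sum_ld_l\,(a_l^2-a_{l+j}^2).
\]
Next, $\int\omega^j\bar v\,Dv=E(v,S^{*j}v)$, so
$2Y_j=E(v)-E(S^{*j}v)+E(v-S^{*j}v)$. The components of $v-S^{*j}v$ are
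$v_l-v_{l+j}$. Consequently
\begin{equation}\label{eq:model}
 Y_j\geq\sum_ld_l\,a_l(a_l-a_{l+j}),\qquad
 Z_i\leq\mathsf z_i:=\sum_la_la_{l+i}.
\end{equation}
The first assertion of the lemma follows from
$2a_la_{l+j}\leq(d_l/d_{l+j})^{1/2}a_l^2+(d_{l+j}/d_l)^{1/2}a_{l+j}^2$.

\emph{The forms $\Delta_j$.} Let $a(x)=a_l$ for $l\leq x<l+1$. Since
$d_l=d(l+\frac12)+\frac3{14}$, \eqref{eq:model} gives
\[
 \Delta_j\geq d\int_0^\infty x\,a(x)\bigl(a(x)-a(x+j)\bigr)\dd x
 -\int_0^j\!\!\int_0^\infty a(x)a(x+\xi)\dd x\dd\xi
 +\frac57(\mathsf z_0-\mathsf z_j).
\]
Here $\mathsf z_0-\mathsf z_j\geq a_0^2/2$. Apply
$2a(x)a(x')\leq(x/x')^{1/2}a(x)^2+(x'/x)^{1/2}a(x')^2$ in both integrals.
We obtain
\[
 \Delta_j\geq\frac5{14}a_0^2-\int_0^\infty x\,\mathsf n(j/x)\,a(x)^2\dd x,
\]
where
\[
 \mathsf n(x)=\sqrt{1+x}+\frac{11}{14\sqrt{1+x}}-\frac{11}7
 -\frac3{14}\sqrt{(1-x)_+}.
\]
The function $\mathsf n$ is convex on $[0,1]$, with $\mathsf n(0)=0$ and
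$\mathsf n(1)<0.4$. For $x>1$, the arithmetic--geometric mean inequality gives
\[
 x^{1/4}\mathsf n'(x)=\frac{x^{1/4}(x+3/14)}{2(1+x)^{3/2}}
 \leq\frac{(x+1/5)^{5/4}}{2(1+x)^{3/2}}<0.3,
\]
the last quotient being largest at $x=19/5$. Thus
$\mathsf n(x)\leq0.4\min\{x,x^{3/4}\}$. Integration over $[l,l+1]$ gives
the stated weights for $l\geq1$, and the bound $0.4j$ for $l=0$. Finally,
\[
 \int_0^1x\,\mathsf n(j/x)\dd x-\frac5{14}
 \leq\frac23\sqrt j+\frac{18}{35\sqrt j}-\frac87\leq0.207\,j^{3/4},
\]
because $\frac23x-\frac87x^3+\frac{18}{35}x^5\leq0.207$ on $[0,1]$.
\end{proof}

Only a statement about the fixed sequence $F$ is left. It is verified in
Appendix~\ref{app}.

\begin{lemma}\label{lem:scalar}
For every $l\geq0$,
\[
 \mathcal M(l):=\frac1{2\sigma sr_1}\Bigl[\sum_{j\geq1}(F_j-F_{j+1})w_j(l)-c
 -\sum_{j\geq1}\gamma_j\min\{0.4\,j,\theta_l\,j^{3/4}\}\Bigr]\geq0.008.
\]
\end{lemma}

\section{Completion of the proof}\label{sec:completion}

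\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\Sigma(P)\geq\sigma$, and choose the conformal map as in
Proposition~\ref{prop:trial}. Proposition~\ref{prop:center} gives
$t\leq3/11$. The coefficients $F_j-F_{j+1}$ and $\gamma_j$ in
\eqref{eq:mass} are nonnegative, so Lemmas~\ref{lem:shift}
and~\ref{lem:scalar} yield
\[
 \mathcal G\geq0.016\,\sigma sr_1\|v\|^2.
\]
On the other hand, \eqref{eq:ritz} forces $\mathcal G\leq0$. Hence $v=0$,
and $J\equiv N$ by \eqref{eq:ode}. Thus $\omega$ is a unimodular multiple
of $z^N$, and $P$ is regular.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $P$ has fewer than $N$ sides, add new points $z_k$ with small masses
$\mu_k$ and renormalize. This produces convex $N$-gons whose weights
converge to $\rho$ in $L^p$ for some $p>1$. Since $H^{1/2}$ of the circle
embeds in every $L^q$ with $q<\infty$, the infima \eqref{eq:Sigma}
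converge. So the perimeter inequality holds for $P$. Multiplying it by
the classical inequality $\sqrt{A(P)}/L(P)\leq\sqrt{A(P_N)}/L(P_N)$ gives
the area inequality.
\end{proof}

\appendix
\section{Elementary bounds for the constants}\label{app}

All decimals are exact, and all roundings are made in the safe
direction. Tails of series are bounded by
$\sum_{k>n}k^{-p}\leq(n+\frac12)^{1-p}/(p-1)$.

\subsection*{An explicit barrier}
Let $r_k^*$ be the value of $r_k$ at $s=1/5$. Put $u_0=0$, and for $k\ne0$ put
\[
 u_k=-\frac{(-0.3)_{|k|}}{(1.3)_{|k|}}>0,\qquad
 u_k'=-\frac{(-0.1)_{|k|}}{(1.1)_{|k|}}>0.
\]
By \eqref{eq:fourier}, $1-\sum u_k\zeta^k$ is a positive multiple of
$|1-\zeta|^{3/5}$. Multiply it by $|1-\zeta|^{-2/5}$, or square it, and use
\eqref{eq:fourier} again. For $k\ne0$ this gives
\begin{equation}\label{eq:conv}
 (r^**u)_k=r_k^*+\kappa_0u_k',\qquad (u*u)_k\leq2u_k,
\end{equation}
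where
\[
 \kappa_0=\frac{\Gamma(1.2)\Gamma(1.3)^2\Gamma(0.8)^2}
 {\Gamma(1.1)^2\Gamma(1.6)\Gamma(0.6)}\in(0.832,0.833).
\]
Quotients of consecutive terms show that $u'_k/r^*_k$ and $ku_k/r^*_k$
decrease for $k\geq1$, while $(5k-1)u_k/r^*_k$ increases. Hence, for $k\ne0$,
\begin{equation}\label{eq:barrier}
 \frac{13}{72}u_k\leq\frac{r_k^*}{5|k|+1},\qquad
 \frac{r_k^*}{5|k|-1}\leq\frac{13}{48}u_k,\qquad
 r_k^*\leq(r^**u)_k\leq1.303\,r_k^*.
\end{equation}
For $|k|\geq2$ we also have $(r^**u)_k\leq1.195\,r_k^*$ and
$|k|u_k\leq0.843\,r_k^*$.

\begin{proof}[Proof of Lemma~\ref{lem:bounds}]
The derivative $\partial_s\log r_k$ is increasing and subadditive in
$|k|$. Therefore $r_jr_{k-j}/r_k$ is nondecreasing in $s$. Since
$|1+Nj|^{-1}\leq5s/(5|j|-1)$, \eqref{eq:barrier} gives
\[
 \sum_{j\ne0}\frac{r_{k-j}r_j}{|1+Nj|}\leq0.353\cdot5s\,r_k\qquad(k\ne0).
\]
View the equations \eqref{eq:eigen} with $k\ne0$ as a system with source
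$W_0=1$. It is a contraction by \eqref{eq:HS}, because
$\sum_{k\ne0}(1+Nk)^{-2}<0.15$. Iteration from zero gives
\begin{equation}\label{eq:W}
 \frac{\sigma r_k}{|1+Nk|}\leq W_k\leq\frac{C\sigma r_k}{|1+Nk|}\quad(k\ne0),
 \qquad C=\frac1{1-1.765\,\sigma s}.
\end{equation}
In particular $W$ is summable, $C\leq1.546$, and $C\leq1.417$ if $N\geq6$.

For $N=5$, \eqref{eq:r} and the terms with $|k|\leq2$ give
\[
 0.038\leq\sum_{k\ne0}\frac{r_k^2}{|1+Nk|}\leq0.0388,\qquad
 \sum_{k\ne0}\frac{N|k|\,r_k^2}{(1+Nk)^2}\leq0.0412.
\]
Both sums decrease with $N$. The equation with $k=0$ reads
$1/\sigma=1+\sum_{k\ne0}r_kW_k$. Thus $1-\sigma\leq0.06\,\sigma^2$, and
$\sigma\geq0.946$.

Let $N=5$. By \eqref{eq:W} and \eqref{eq:barrier}, $W_k\geq0.17u_k$ for
$k\ne0$. So $(r*W)_k\geq1.17r_k$, and the lower bound in \eqref{eq:W}
improves by the factor $1.17$. This gives
$1/\sigma\geq1+1.17\cdot0.946\cdot0.038$. Hence $\sigma\leq0.96$ and
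$C\leq1.513$. The stated bounds for $W_{-1}$ and $N\sum|k|W_k^2$ now follow
from \eqref{eq:W} for all $N\geq5$.

Next we use
\[
 F_k=W_k+W_{-k}+\sum_{j\ne0,-k}W_jW_{j+k}.
\]
Dropping the sum gives $f_k\geq r_k/(kr_1)\geq k^{-2}$, and
$f_k\geq1.17k^{-8/5}$ when $N=5$. For $N=5$ and $k=1$ we keep more terms.
By \eqref{eq:conv},
\[
 (r*W)_{\pm1}-W_{\pm1}-\tfrac16W_{\mp1}
 \geq r_1+0.17\bigl((r^**u)_1-\tfrac76u_1\bigr)\geq0.2595.
\]
Thus $x=W_{-1}/\sigma$ and $y=W_1/\sigma$ satisfy
\[
 4x\geq0.2595+0.946(x+y/6),\qquad 6y\geq0.2595+0.946(y+x/6).
\]
It follows that $f_1\geq10(x+y)\geq1.41$.

For the upper bounds let $k\geq2$, and suppose $(r*W)_{\pm k}\leq C'r_k$.
By \eqref{eq:W}, \eqref{eq:conv} and the monotonicity in $s$ noted above,
\[
 f_k\leq\left[\frac{4C'}{4-s^2}
 +25\,\sigma s\,C^2\Bigl(\frac{13}{48}\Bigr)^2\cdot0.843\right]\frac{r_k}{kr_1}.
\]
For $N=5$ we may take $C'=1+1.195\cdot\frac{13}{48}\sigma C\leq1.4701$.
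The bracket is then at most $2.165$, and $r_k/r_1\leq1.016k^{-3/5}$.
For $N\geq6$ we take $C'=C$. The bracket is at most $1.95$, and
$r_k/r_1\leq1.015k^{-2/3}$, since this quotient increases with $s$.
\end{proof}

\subsection*{A fractional moment}
Put $p_1=0.377$ and $p_k=\min\{0.52,\ 1.14k^{-1/4}\}$ for $k\geq2$. We claim that
\begin{equation}\label{eq:moment2}
 \sum_{j\geq1}\gamma_j\,j^{3/4}\leq\sum_{k\geq1}p_kF_k.
\end{equation}
The left side equals $\sum\lambda_k\varpi_k$, where
$\varpi_k=s(k-1)^{3/4}+\sum_jg_{k,j}j^{3/4}$. Let $q=3/4-s$. Summation by
parts, followed by the inequalities of Chebyshev and Jensen on each
interval $[j-1,j]$, gives
\[
 \sum_{j\geq1}\frac{j^q}{(k+j)(k+j+1)}=\sum_{j\geq1}\frac{j^q-(j-1)^q}{k+j}
 \leq\int_0^\infty\frac{qx^{q-1}\dd x}{k+\frac12+x}
 =\frac{\pi q}{\sin\pi q}\Bigl(k+\frac12\Bigr)^{q-1}.
\]
Since $(1-s)_j/j!\leq j^{-s}/\Gamma(1-s)$, we obtain
\[
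 \sum_jg_{k,j}j^{3/4}\leq\frac{q\sin\pi s}{\sin\pi q}\cdot
 \frac{k\,\Gamma(k+1+s)}{k!\,(k+\frac12)^{1/4+s}}.
\]
The first factor equals $\sqrt2\,q/(1+\cot\pi s)$. It increases with $s$
and is below $0.328$ at $s=1/5$. The second factor is at most $k^{3/4}$,
because $\Gamma(k+1+s)\leq k!\,(k+1)^s$. For $k=1$ it increases with $s$
and is below $0.919$. Hence
\[
 \varpi_1\leq0.3015,\qquad\varpi_k\leq0.2(k-1)^{3/4}+0.328k^{3/4}.
\]
By \eqref{eq:lambda}, the claim follows from
\begin{equation}\label{eq:super}
 (k-0.2)p_k-0.4\sum_{j<k}p_j\geq\varpi_k\qquad(k\geq1).
\end{equation}
For the sequence $0.377,0.52,0.52,\dots$, the left side is $0.3016$ at
$k=1$ and $0.312k+0.1612$ afterwards. This exceeds the concave bound for
$\varpi_k$ at $k=2,3,4$, with a larger gap at $4$ than at $3$, and so for
all $k\geq2$. For the sequence $1.14k^{-1/4}$, the left side is at least
$1.14\cdot\frac7{15}k^{3/4}\geq\varpi_k$. The minimum of two solutions of
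\eqref{eq:super} is again a solution, which proves \eqref{eq:moment2}.

\subsection*{The scalar comparison}
\begin{proof}[Proof of Lemma~\ref{lem:scalar}]
The function $\mathsf w$ is increasing, and on $(0,1]$
\[
 \frac{\mathsf w(x)}x\geq\frac1{4+3x}+\frac1{4-x}\geq\frac{(1+\sqrt3)^2}{16}.
\]
Also $\mathsf w(1)>0.646$. Therefore $w_j(l)\geq0.733\min\{j,l+1\}$ for
$l\geq1$, and
\begin{equation}\label{eq:head}
 \sum_j(f_j-f_{j+1})w_j(l)\geq0.733\sum_{k\leq l+1}f_k.
\end{equation}

\emph{Levels $l\geq60$.} Use \eqref{eq:head} and \eqref{eq:moment1}.
For $N=5$, Lemma~\ref{lem:bounds} gives
\begin{align*}
 \mathcal M(l)&\geq\Bigl(0.733-\frac23\Bigr)\sum_{k\leq61}f_k
 +\frac1{15}\sum_kr_kf_k-\frac23\sum_{k>61}f_k\\
 &\geq0.1823+0.0330-0.2065>0.008.
\end{align*}
For $N\geq6$ we have $(1-2s)^{-1}\leq3/2$ and $c\leq\sum_{k\geq1}F_k$, so
\[
 \mathcal M(l)\geq0.133\sum_{k\leq61}f_k-0.6\sum_{k>61}f_k>0.09.
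\]

\emph{Levels $l\leq59$.} By \eqref{eq:moment2}, on a range
$l_1\leq l\leq l_2$ we have
\begin{equation}\label{eq:rows}
 \mathcal M(l)\geq\sum_{k\geq1}\bigl(h_k-r_k-\theta_{l_2}p_k\bigr)f_k.
\end{equation}
Here $h_k=0.733\cdot\one_{k\leq l_1+1}$ if $l_1\geq2$, by \eqref{eq:head}.
For the single levels $l=0$ and $l=1$ we take
$h_k=(w_k(l)-w_{k-1}(l))\one_{k\leq5}$. Replace $r_1$ by $1/4$ if $N=5$ and
by $1/5$ if $N\geq6$, and replace the other $r_k$ by their upper bounds
\eqref{eq:r}. Then replace each $f_k$ by its lower or upper bound from
Lemma~\ref{lem:bounds}, according to the sign of its coefficient.
Table~\ref{tab} records the resulting lower bounds.

\begin{table}[ht]
\centering
\caption{Lower bounds for $\mathcal M(l)$ from \eqref{eq:rows}.}\label{tab}
\begin{tabular}{lcccccccc}
\toprule
$l$&$0$&$1$&$2$&$3$--$5$&$6$--$12$&$13$--$27$&$28$--$45$&$46$--$59$\\
\midrule
$N=5$&$0.015$&$0.15$&$0.08$&$0.04$&$0.06$&$0.04$&$0.04$&$0.015$\\
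$N\geq6$&$0.06$&$0.14$&$0.09$&$0.06$&$0.07$&$0.07$&$0.07$&$0.06$\\
\bottomrule
\end{tabular}
\end{table}

As an illustration, take $N=5$ and $l=0$. Then $h_1\geq0.6881$, and
\[
 \sum_{k=2}^5h_kk^{-8/5}\geq0.032,\qquad
 0.254\sum_{k\geq2}k^{-11/5}\leq0.1247,\qquad
 \sum_{k\geq2}p_kk^{-8/5}\leq0.630.
\]
Consequently
\[
 \mathcal M(0)\geq1.41\,(0.6881-0.25-0.207\cdot0.377)
 -2.2\,(0.1247+0.207\cdot0.630-0.032)>0.015.
\]
Every entry of the table exceeds $0.008$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAR}
G. E. Andrews, R. Askey and R. Roy,
\emph{Special Functions}, Cambridge University Press, Cambridge, 1999.
\bibitem{Carleson}
L. Carleson, \emph{A representation formula for the Dirichlet integral},
Math. Z. \textbf{73} (1960), 190--196.
\bibitem{CGHLY}
Z. Cheng, C. Gui, Y. Hu, Q. Li and R. Yao,
\emph{Global strict monotonicity and asymptotics of the first Steklov eigenvalue for regular polygons},
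preprint (2026), arXiv:2603.25116.
\bibitem{DS}
G. Dai and Y. Sun, \emph{Sharp Neumann eigenvalue means on triangles},
preprint (2026), arXiv:2609.38953.
\bibitem{Davies}
Davies, \emph{The equilateral triangle maximises the first Steklov eigenvalue among triangles},
preprint (2026), Hexagon 2611.00629, as cited in \cite{LXS}.
\bibitem{Dubinin}
V. N. Dubinin,
\emph{Condenser Capacities and Symmetrization in Geometric Function Theory},
Birkh\"auser, Basel, 2014.
\bibitem{EO}
R. Endo and B. Osting,
\emph{Maximizing the fundamental Laplace--Neumann eigenvalue on quadrilaterals},
preprint (2026), arXiv:2609.02784.
\bibitem{GP}
A. Girouard and I. Polterovich, \emph{Spectral geometry of the Steklov problem},
J. Spectr. Theory \textbf{7} (2017), 321--359.
\bibitem{Hersch}
J. Hersch,
\emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes},
C. R. Acad. Sci. Paris S\'er. A--B \textbf{270} (1970), A1645--A1648.
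\bibitem{LS}
R. S. Laugesen and B. A. Siudeja,
\emph{Maximizing Neumann fundamental tones of triangles},
J. Math. Phys. \textbf{50} (2009), 112903.
\bibitem{Li}
Y. Li, \emph{A proof of the polygonal Faber--Krahn inequality},
preprint (2026), arXiv:2611.27968.
\bibitem{LXN}
S. Luo and B. Xie,
\emph{The regular $N$-gon maximizes first positive Neumann eigenvalue among simple polygons with at most $N$ sides and fixed area},
preprint (2026), arXiv:2611.26729.
\bibitem{LXS}
S. Luo and B. Xie,
\emph{The regular polygon maximizes the first positive Steklov eigenvalue among simple polygons at fixed area},
preprint (2026), arXiv:2611.33253.
\bibitem{Pan}
Pan, \emph{The square maximizes the first nonzero Steklov eigenvalue among convex quadrilaterals},
preprint (2026), Hexagon 2611.00777, as cited in \cite{LXS}.
\bibitem{PS}
G. P\'olya and G. Szeg\H{o},
\emph{Isoperimetric Inequalities in Mathematical Physics},
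Princeton University Press, Princeton, 1951.
\bibitem{Szego}
G. Szeg\H{o}, \emph{Inequalities for certain eigenvalues of a membrane of given area},
J. Rational Mech. Anal. \textbf{3} (1954), 343--356.
\bibitem{NF}
B. Sz.-Nagy and C. Foias,
\emph{Harmonic Analysis of Operators on Hilbert Space}, North-Holland, Amsterdam, 1970.
\bibitem{Wang}
H. Wang, \emph{The P\'olya--Szeg\H{o} inequalities for polygons},
preprint (2026), arXiv:2611.22305.
\bibitem{Weinstock}
R. Weinstock, \emph{Inequalities for a classical eigenvalue problem},
J. Rational Mech. Anal. \textbf{3} (1954), 745--753.
\end{thebibliography}
\end{document}
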